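\documentclass[a4paper, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb, mathtools}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\mchi}{\chi_{\rm m}}
\newcommand{\op}{o_{\Prob}(1)}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\low}{low}
\newcommand{\defi}[1]{\textit{#1}}

\title{Sharp exponential bounds for simplex-avoiding sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{05D10, 52C10, 60D05}

\begin{document}

\begin{abstract}
  We prove that a measurable subset of~$\R^n$ containing no~$k$ points at
  mutual distance~$1$ has upper density at most
  $(1+\sqrt{k/(k-1)}+o(1))^{-n}$, and that the reciprocal bounds the
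  chromatic number for arbitrary colorings.  Regular simplices are thus
  exponentially Ramsey with base~$2$, and~$2$ is the best base valid for
  all~$k$.  On the sphere, we show that caps give the exponential rate of
  the largest sets without~$k$ points of pairwise inner product~$t$ if and
  only if~$t \leq (k-1)/(2k-1)$.
\end{abstract}

\maketitle

\section{Introduction}

A set in a space of high dimension that contains no regular simplex of a
prescribed size must be exponentially sparse.  Castro-Silva, Oliveira,
Slot, and Vallentin~\cite{CSOSV} gave an analytic proof of this by means of
a recursive version of the Lovász theta number.  The base of their
exponential tends to~$1$ as the number~$k$ of vertices grows, and so do the
bases obtained since by combinatorial methods.

We will show that this loss is unnecessary.  We bound the density directly,
without the theta number.  The resulting bases are optimal on the sphere in
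a range of inner products for each~$k$, and they are optimal in the
limit~$k \to \infty$ both on the sphere and in Euclidean space.

\subsection{Unit sphere}

Let~$k \geq 2$ and~$t \in [-1/(k-1), 1)$.  Following~\cite{CSOSV}, a
\defi{$(k,t)$-simplex} consists of~$k$ points of the unit
sphere~$S^{n-1} \subseteq \R^n$ with all pairwise inner products equal
to~$t$.  Let~$\alpha(S^{n-1},k,t)$ be the supremum of the normalized
surface measure~$\omega(I)$ over all measurable sets~$I$ containing no such
simplex.

Exponential decay of this parameter for~$t > 0$ is part of the main theorem
of~\cite{CSOSV}; see Frankl and Rödl~\cite{FR87, FR04} for earlier Ramsey
theorems on spheres, Zakharov~\cite{Zakharov} for~$t = 0$ and growing~$k$,
and Guruswami and Li~\cite{GL} for counting results.  The
case~$(k,t) = (2,0)$ is the subject of Kalai's double-cap conjecture, which
Ibiapina, Gomes, Pio, Belo, and Ferreira~\cite{IGPBF} prove in a recent
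preprint.  We know of no other nontrivial case in which the exponential
rate has been determined.

The obvious construction is the largest open cap too small to hold a
$(k,t)$-simplex; its measure is~$(\sqrt{(k-1)(1-t)/k} + o(1))^n$.
Put~$t_k = (k-1)/(2k-1)$ and
\[
  c(k,t) = \begin{cases}
    \sqrt{(k-1)(1-t)/k}&\text{if~$t \leq t_k$,}\\[.5ex]
    \bigl(\sqrt{t} + \sqrt{t + 1/(k-1)}\bigr)^{-1}&\text{if~$t > t_k$.}
  \end{cases}
\]

\begin{theorem}
  \label{thm:sphere}
  For fixed~$k \geq 2$ and~$t \in [-1/(k-1), 1)$ we have
  \begin{equation}
    \label{eq:main}
    \alpha(S^{n-1},k,t) \leq (c(k,t) + o(1))^n.
  \end{equation}
  Moreover:
  \begin{itemize}
  \item[(i)] if~$t \leq t_k$, then equality holds in~\eqref{eq:main};
  \item[(ii)] if~$t > t_k$, then
    $\liminf_n \alpha(S^{n-1},k,t)^{1/n} > \sqrt{(k-1)(1-t)/k}$;
  \item[(iii)] for every~$t \in [0,1)$,
    \[
      \lim_{k\to\infty} \liminf_{n\to\infty} \alpha(S^{n-1},k,t)^{1/n}
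      = \lim_{k\to\infty} c(k,t) =
      \begin{cases}
        \sqrt{1-t}&\text{if~$t \leq 1/2$,}\\
        1/(2\sqrt{t})&\text{if~$t > 1/2$.}
      \end{cases}
    \]
  \end{itemize}
\end{theorem}

For instance, the largest measure of a set without~$k$ pairwise orthogonal
vectors is~$(1 - 1/k + o(1))^{n/2}$.

\subsection{Euclidean space}

A \defi{unit $k$-simplex} consists of~$k$ points of~$\R^n$ at mutual
distance~$1$.  Let~$\alpha(\R^n,k)$ be the supremum of
$\limsup_{T\to\infty} (2T)^{-n} \vol(I \cap [-T,T]^n)$ over all measurable
sets~$I$ containing no unit $k$-simplex.  For~$k \geq 3$ the bound
of~\cite{CSOSV} is $(1 - 1/(9(k-1)^2) + o(1))^n$, refined
to~$(0.95622 + o(1))^n$ for~$k = 3$.  For~$k = 2$, Davies~\cite{Davies}
recently proved that~$\alpha(\R^n,2) \leq (2 + o(1))^{-n}$, improving on
the base~$1.268$ of Bachoc, Passuello, and Thiery~\cite{BPT}.

\begin{theorem}
  \label{thm:euclid}
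  For fixed~$k \geq 2$ we have
  $\alpha(\R^n,k) \leq \bigl(1 + \sqrt{k/(k-1)} + o(1)\bigr)^{-n}$.
\end{theorem}

\subsection{Euclidean Ramsey theory}

Write~$\chi(\R^n,k)$ for the least number of colors in a coloring of~$\R^n$
without a monochromatic unit $k$-simplex, and~$\mchi(\R^n,k)$ for the same
number when the color classes must be measurable.  Exponential growth
of~$\chi(\R^n,k)$ goes back to Frankl and Wilson~\cite{FW} for~$k=2$ and to
Frankl and Rödl~\cite{FR87} in general.

Kupavskii, Sagdeev, and Zakharov~\cite{KSZ} found a product construction
that gives the base~$(1.239\ldots)^{1/k}$; Akhiiarov, Koshelev, Kupavskii,
and Raigorodskii~\cite{AKKR} improved the constants.  Davies~\cite{Davies}
showed that for~$n \geq 4$ finite unit-distance graphs have independence
ratio arbitrarily close to~$\alpha(\R^n,2)$.  This gives the base~$2$
for~$k = 2$ and, through the product construction, the base~$2^{1/k}$
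for~$k \geq 3$.

\begin{theorem}
  \label{thm:ramsey}
  \leavevmode
  \begin{itemize}
  \item[(i)] For fixed~$k \geq 2$ we have
    $\chi(\R^n,k) \geq \bigl(1 + \sqrt{k/(k-1)} + o(1)\bigr)^n$.
  \item[(ii)] For every~$\delta > 0$ there is~$k_0$ such that
    $\mchi(\R^n,k) \leq (2+\delta)^n$ for all~$k \geq k_0$ and all
    large~$n$.
  \end{itemize}
\end{theorem}

Since~$\chi$ and~$1/\alpha$ are both at most~$\mchi$, the exponential bases
of all three parameters tend to~$2$ as~$k \to \infty$.  For~$k = 2$, $3$,
and~$4$ the lower bounds for the base rise from $2$, $1.259$, and~$1.189$
to $2.414$, $2.224$, and~$2.154$.

We do not determine the base for a fixed~$k$ in Euclidean space, nor on the
sphere when~$t > t_k$.  For~$k=2$ the best upper bound for the chromatic
number has base~$3\sqrt{3}/2 = 2.598\ldots$, due to Hoffman and to Davies
(see~\cite{Davies, Davies2}).  Davies conjectured that one of the bases~$2$
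and~$3\sqrt{3}/2$ is the truth; Theorem~\ref{thm:ramsey} excludes the
first.

The proof of~\eqref{eq:main} has three steps.  In~\S\ref{sec:approx} we
replace a simplex-avoiding set by a finite set that avoids even approximate
simplices.  In~\S\ref{sec:ball} we bound the mean width of such a set when
it lies in a small ball.  In~\S\ref{sec:sphere} a diffusion locates a small
ball in which the set has large mean width.  Euclidean space and arbitrary
colorings are treated in~\S\ref{sec:euclid}, and the constructions are
in~\S\ref{sec:constructions}.

\subsection{Notation and preliminaries}

Put~$\ell = \binom{k}{2}$, and let~$r_k = \sqrt{(k-1)/(2k)}$ be the
circumradius of a unit $k$-simplex.  A $(k,t)$-simplex has edge
length~$d = \sqrt{2(1-t)}$.  Define~$a$, $\phi \in (0,\pi/2]$ by
\[
  \sin a = d r_k \qquad\text{and}\qquad \cos^2\phi = \max\{t, 0\}.
\]
Then~$\cos^2 a = (1 + (k-1)t)/k$, we have~$a + \phi \geq \pi/2$ exactly
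when~$t \leq t_k$, and the addition formula for the sine gives
\begin{equation}
  \label{eq:c-angles}
  c(k,t) = \frac{\sin a}{\sin \min\{a + \phi, \pi/2\}}.
\end{equation}
For~$0 < \epsilon < d^2$, an \defi{$\epsilon$-simplex of edge~$d$} is a set
of~$k$ points whose squared distances all lie
in~$[d^2 - \epsilon, d^2 + \epsilon]$.

Angular distance on the sphere is denoted by~$\dist$,
and~$V_s = \{\, y : \dist(y,V) \leq s\,\}$.  We use three standard facts: a
cap of radius~$s \in (0,\pi/2]$ has measure $(\sin s + o(1))^n$; for a unit
vector~$z$ the set~$\{\, x : x\cdot z \geq \eta\,\}$ has measure at
most~$e^{-\eta^2 n/2}$; and the sphere can be partitioned into at
most~$C_\eta^n$ Borel sets of angular diameter at most~$\eta$.

A \defi{Gaussian vector} will always have mean~$0$ and covariance~$n^{-1}$
times the identity, so its norm tends to~$1$ in probability.  For a finite
set~$V \subseteq \R^n$ and a Gaussian vector~$\xi$ we put
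\[
  h_V(y) = \max_{v \in V} v\cdot y \qquad\text{and}\qquad
  w(V) = \E\, h_V(\xi),
\]
and call~$w(V)$ the \defi{width} of~$V$; it is translation invariant.
If~$V$ lies in the unit ball, then~$h_V$ is $1$-Lipschitz, and the Gaussian
Poincaré inequality shows that~$h_V(\xi)$ has variance at most~$1/n$.
Hence, for~$p > 0$,
\begin{equation}
  \label{eq:chebyshev}
  \Prob(h_V(\xi) \geq u) \geq p \quad\Longrightarrow\quad
  w(V) \geq u - (pn)^{-1/2}.
\end{equation}
For~$\lambda > 0$ the Gaussian kernel is positive semidefinite, so there
are unit vectors~$\Phi_\lambda(v)$, for~$v \in V$, in a finite-dimensional
space such that
\begin{equation}
  \label{eq:feature}
  e^{-\lambda\|v-v'\|^2} = \Phi_\lambda(v) \cdot \Phi_\lambda(v').
\end{equation}

In~\S\ref{sec:ball} and~\S\ref{sec:sphere} we argue by contradiction from
an infinite set of dimensions in which there is a counterexample.  We fix a
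nonprincipal ultrafilter on this set and take all limits in~$n$ along it;
$\op$ denotes a term that tends to~$0$ in probability.  The laws of a
uniformly bounded sequence~$Z = (Z_n)$ of real random variables then have a
weak limit, and we write~$\low(Z)$ for the least point of its support.
Thus~$Z \geq \low(Z) - \op$, and
$\lim_n \Prob(|Z - \low(Z)| < \delta) > 0$ for every~$\delta > 0$.  It
follows that
\begin{equation}
  \label{eq:laplace}
  \low(Z) = \lim_{\lambda\to\infty} -\frac{1}{\lambda}
  \log \lim_n \E\, e^{-\lambda Z}.
\end{equation}

\section{Approximate simplices}
\label{sec:approx}

Fix~$k$ and~$t$.  The following theorem reduces our problem to finite sets.

\begin{theorem}
  \label{thm:finite}
  For all~$\gamma \in (0,1)$ and~$\eta > 0$ there is~$\epsilon > 0$ such
  that the following holds for large~$n$.  If a measurable
  set~$I \subseteq S^{n-1}$ with~$\omega(I) \geq \gamma^n$ contains no
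  $(k,t)$-simplex, then there is a finite set~$V \subseteq I$
  with~$\omega(V_\eta) \geq \gamma^n/4$ that contains no $\epsilon$-simplex
  of edge~$d$.
\end{theorem}

For the proof we need to know that approximate simplices in~$I$ are very
rare.  We use that their density vanishes in a whole neighborhood of the
forbidden configuration; for pairs in~$\R^n$ this is also exploited by
Davies~\cite{Davies}.

\begin{lemma}
  \label{lem:rare}
  Let~$n$ be large in terms of~$k$ and let~$0 < \epsilon \leq 1/2$.  If a
  compact set~$I \subseteq S^{n-1}$ contains no $(k,t)$-simplex, then
  \[
    \omega^k\{\, \bx \in I^k : |x_i\cdot x_j - t| \leq \epsilon
    \text{ for all~$i < j$}\,\}
    \leq 2\ell n^\ell (15\ell\epsilon)^{\lfloor n/4\rfloor}.
  \]
\end{lemma}

\begin{proof}
Let~$\mu$ be the image of the restriction of~$\omega^k$ to~$I^k$ under the
map $\bx \mapsto (x_i\cdot x_j - t)_{i<j} \in \R^\ell$.  By
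compactness,~$\mu$ vanishes in a neighborhood of~$0$.

For~$s > 0$, the Funk-Hecke formula~\cite[Chapter~9]{AAR} shows that the
operator on~$L^2(\omega)$ with kernel~$e^{\mathrm{i} s x\cdot y}$ acts on
spherical harmonics of degree~$j$ as the scalar
\[
  \mathrm{i}^j\, \Gamma(n/2) (2/s)^{n/2-1} J_{j+n/2-1}(s).
\]
These Bessel functions are bounded by~$1$
and~$\Gamma(n/2) \leq (n/2)^{n/2-1}$, so the operator has norm at
most~$(n/s)^{n/2-1}$.  Now consider
$\widehat{\mu}(\theta) = \int e^{\mathrm{i}\theta\cdot u}\, d\mu(u)$.  If
all points but~$x_i$ and~$x_j$ are fixed, the integrand has the form
$F(x_i) G(x_j) e^{\mathrm{i}\theta_{ij} x_i\cdot x_j}$ with~$|F|$,
$|G| \leq 1$.  Therefore
\[
  |\widehat{\mu}(\theta)| \leq \min\{1, (n/\|\theta\|_\infty)^{n/2-1}\}.
\]

Let~$m = \lfloor n/4\rfloor$.  If~$n/2 \geq m + \ell + 2$, then
\[
  \int \|\theta\|_\infty^m |\widehat{\mu}(\theta)|\, d\theta
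  \leq \ell 2^\ell n^{m+\ell} \int_0^\infty s^{m+\ell-1}
  \min\{1, s^{1-n/2}\}\, ds \leq 2\ell 2^\ell n^{m+\ell}.
\]
So~$\mu$ has a density~$g$ of class~$C^m$, all of whose derivatives vanish
at~$0$.  For~$\|u\|_\infty \leq \epsilon$, Taylor's theorem and Fourier
inversion give
\[
  g(u) \leq \frac{1}{(2\pi)^\ell m!} \int |u\cdot\theta|^m
  |\widehat{\mu}(\theta)|\, d\theta
  \leq 2\ell n^\ell \frac{(\ell\epsilon n)^m}{m!}
  \leq 2\ell n^\ell (15\ell\epsilon)^m,
\]
where we used~$m! \geq (m/e)^m$ and~$n \leq 5m$.  Integrate over the
cube~$[-\epsilon,\epsilon]^\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Take a compact~$I' \subseteq I$ with~$\omega(I') \geq \gamma^n/2$, and
partition it into $N \leq C_\eta^n$ Borel parts of angular diameter at
most~$\eta$.  The parts of measure at least~$\gamma^n/(4N)$ have total
measure at least~$\gamma^n/4$.  Form~$V$ by picking a uniformly random
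point from each of them, independently;
then~$\omega(V_\eta) \geq \gamma^n/4$.  By Lemma~\ref{lem:rare}, the
expected number of $\epsilon$-simplices of edge~$d$ in~$V$ is at most
\[
  (4C_\eta^n \gamma^{-n})^k \cdot 2\ell n^\ell
  (15\ell\epsilon)^{\lfloor n/4\rfloor}.
\]
This tends to~$0$ if~$(15\ell\epsilon)^{1/4} < (\gamma/C_\eta)^k$.
\end{proof}

\section{Simplex-avoiding sets in a small ball}
\label{sec:ball}

A subset of an open ball of radius~$r_k$ contains no unit $k$-simplex, and
its width can approach~$r_k$.  Inside a ball of radius~$1/\sqrt{2}$ one
cannot do better.

\begin{theorem}
  \label{thm:ball}
  Let~$k \geq 1$, $\epsilon \in (0,1)$, and~$w > r_k$.  For large~$n$,
  every finite set~$V \subseteq \R^n$ with~$w(V) \geq w$ that lies in a
  closed ball of radius~$1/\sqrt{2}$ contains an $\epsilon$-simplex of
  edge~$1$ on~$k$ vertices.
\end{theorem}

As in~\cite{CSOSV}, we will choose one vertex and recurse on its neighbors.
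To choose it we need the two-constants theorem~\cite[Chapter~4]{Ransford},
in the following form.  Let~$J \subseteq (-1,1)$ be a closed interval of
positive length.  There is a continuous function~$u$ on the open unit disk
with~$u = 1$ on~$J$, namely the harmonic measure of~$J$, such that every
holomorphic function on the disk with~$|f| \leq 1$ everywhere
and~$|f| \leq \delta < 1$ on~$J$ satisfies~$|f(z)| \leq \delta^{u(z)}$.

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
We use induction on~$k$, the case~$k = 1$ being trivial.  Let~$k \geq 2$
and suppose there are counterexamples~$V$ in infinitely many dimensions; we
may center the balls at the origin.  Let~$T(y)$ be a point of~$V$
with~$T(y)\cdot y = h_V(y)$, ties being broken by a fixed ordering.

Take independent Gaussian vectors~$\xi$ and~$\zeta$.  For~$\rho \in (-1,1)$
put
\[
  \xi' = \rho\xi + \sqrt{1-\rho^2}\,\zeta,\qquad X = T(\xi),\qquad
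  X' = T(\xi'),\qquad m(\rho) = \low(\|X-X'\|^2).
\]
Since~$X$ is bounded and independent of~$\zeta$, we have
$X\cdot\xi' = \rho h_V(\xi) + \op$.  By symmetry,
$X'\cdot\xi = \rho h_V(\xi') + \op$.  Both~$h_V(\xi)$ and~$h_V(\xi')$ are
at least~$w - \op$, so
\begin{align}
  (X-X')\cdot(\xi-\xi') &\geq 2(1-\rho)w - \op, \label{eq:stretch}\\
  X'\cdot\zeta &\geq \sqrt{1-\rho^2}\, w - \op. \label{eq:link}
\end{align}
As~$\|\xi-\xi'\|^2 = 2(1-\rho) + \op$, it follows from~\eqref{eq:stretch}
that~$m(\rho) \geq 2(1-\rho)w^2$.  Put~$\rho_0 = -1/(k-1)$.
Then~$2(1-\rho_0)w^2 = w^2/r_k^2 > 1$, so~$m(\rho) > 1$ for~$\rho$ slightly
larger than~$\rho_0$.  On the other hand~$m(0) \leq 1$, because
for~$\rho = 0$ we have $\E\|X-X'\|^2 \leq 2\E\|X\|^2 \leq 1$.

We claim that~$|m(\rho) - 1| < \epsilon$ for some~$\rho \in (\rho_0, 0]$.
Suppose not, and let
\[
  \rho^* = \inf\{\, \rho \in (\rho_0,0] : m(\rho) \leq 1-\epsilon\,\}.
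\]
Then~$\rho^* > \rho_0$ and~$m \geq 1+\epsilon$ on~$(\rho_0,\rho^*)$.
Use~\eqref{eq:feature} and expand~$\Phi_\lambda \circ T$ in Hermite
polynomials to get
\[
  \E\, e^{-\lambda\|X-X'\|^2} = \sum_{j=0}^\infty b_j \rho^j,
  \qquad\text{where~$b_j \geq 0$ and~$\textstyle\sum_j b_j = 1$;}
\]
here~$b_j$ is the squared norm of the component of degree~$j$.  Taking
limits coefficient by coefficient, we see that
$f_\lambda(\rho) = \lim_n \E\, e^{-\lambda\|X-X'\|^2}$ extends to a
holomorphic function on the unit disk that is bounded by~$1$.

On~$(\rho_0,\rho^*)$ we have~$|f_\lambda| \leq e^{-\lambda(1+\epsilon)}$,
and by continuity the same holds at~$\rho^*$.  Apply the two-constants
theorem with~$J = [(\rho_0+\rho^*)/2, \rho^*]$ and
then~\eqref{eq:laplace} to obtain~$m(\rho) \geq (1+\epsilon) u(\rho)$ for
all~$\rho \in (-1,1)$.  Since~$u$ is continuous and~$u(\rho^*) = 1$, we
get~$m > 1$ in a neighborhood of~$\rho^*$.  This contradicts the definition
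of~$\rho^*$, and the claim follows.

Fix~$\rho$ as in the claim.  Since~$(1-\rho_0^2) r_k^2 = r_{k-1}^2$, there
is~$w'$ with $r_{k-1} < w' < \sqrt{1-\rho^2}\,w$.  For~$x \in V$, let
$N(x) = \{\, v \in V : |\|v-x\|^2 - 1| \leq \epsilon\,\}$.  By the claim
and~\eqref{eq:link}, with probability bounded away from~$0$ we have both
$X' \in N(X)$ and~$X'\cdot\zeta \geq w'$.  As~$X$ is independent
of~$\zeta$, there is a point~$x \in V$ for which
$\Prob(h_{N(x)}(\zeta) \geq w')$ is bounded away from~$0$.
Now~\eqref{eq:chebyshev} gives~$w(N(x)) \geq w' - o(1)$, so by
induction~$N(x)$ contains an $\epsilon$-simplex of edge~$1$ on~$k-1$
vertices.  Adding~$x$ to it yields a contradiction.
\end{proof}

\section{Simplex-avoiding sets on the sphere}
\label{sec:sphere}

We now remove the assumption that the set lies in a small ball.

\begin{theorem}
  \label{thm:neighborhood}
  If~$c(k,t) < \gamma < 1$, then there is~$\eta > 0$ with the following
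  property.  For every~$\epsilon \in (0,d^2)$ and large~$n$, every finite
  set~$V \subseteq S^{n-1}$ with~$\omega(V_\eta) \geq \gamma^n$ contains an
  $\epsilon$-simplex of edge~$d$.
\end{theorem}

This implies~\eqref{eq:main}.  Indeed,
given~$c(k,t) < \gamma < \gamma' < 1$, take~$\eta$ as above and
then~$\epsilon$ from Theorem~\ref{thm:finite} applied to~$\gamma'$
and~$\eta$.  For large~$n$ we have~$(\gamma')^n/4 \geq \gamma^n$, so the
two theorems together rule out a simplex-avoiding set of measure at
least~$(\gamma')^n$.

The proof requires a lemma saying that the least typical distance between
independent samples is always the edge length of large approximate
simplices.

\begin{lemma}
  \label{lem:cluster}
  For each~$n$, let~$X^1$, $X^2$, \dots\ be random points of~$S^{n-1}$ that
  are independent and identically distributed conditionally on some random
  variable.  Put~$D_{ij} = \|X^i - X^j\|^2$ and~$m = \low(D_{12})$.  Then
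  for all~$L \geq 2$ and~$\delta > 0$,
  \[
    \lim_n \Prob(|D_{ij} - m| \leq \delta
    \text{ for all~$i < j \leq L$}) > 0.
  \]
\end{lemma}

\begin{proof}
Let~$\delta' = \delta / (3\binom{L}{2})$, and take~$M \geq L$ with
$(m+\delta')M/(M-1) \leq m + 2\delta'$.  We have
$p = \lim_n \Prob(D_{12} \leq m+\delta') > 0$.  Jensen's inequality, applied
twice conditionally and once more to remove the conditioning, shows that
with limiting probability at least~$p^{M^2}$ we have
$D_{ij} \leq m + \delta'$ for all~$i \leq M < j \leq 2M$.  With probability
tending to~$1$ we also have~$D_{ij} \geq m - \delta'$ for
all~$i < j \leq 2M$.  Suppose both events occur.

Expanding $\|\sum_{i \leq M} X^i - \sum_{M < j \leq 2M} X^j\|^2 \geq 0$
gives
\[
  \sum_{i < j \leq M} D_{ij} + \sum_{M < i < j \leq 2M} D_{ij}
  \leq \sum_{i \leq M < j \leq 2M} D_{ij} \leq M^2 (m + \delta').
\]
So the nonnegative numbers~$D_{ij} - m + \delta'$ have average at
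most~$3\delta'$ over the $M(M-1)$ pairs on the left.  Hence one of the two
halves contains~$L$ indices over whose pairs these numbers sum to at
most~$\delta$.  There are at most~$\binom{2M}{L}$ choices for the indices,
and the lemma follows by exchangeability.
\end{proof}

The first step below turns slow growth of the neighborhoods of~$V$ into a
diffusion with small drift that stays near~$V$.  It is in the spirit of
Brooks's bound for the spectrum in terms of volume growth~\cite{Brooks}.

\begin{proof}[Proof of Theorem~\ref{thm:neighborhood}]
Let~$\beta_0 = \min\{a+\phi, \pi/2\}$.  By~\eqref{eq:c-angles} we can
choose~$\eta > 0$ such that
\[
  a + 2\eta < \pi/2 \qquad\text{and}\qquad
  \sin(a + 2\eta) < \gamma \sin\beta_0.
\]
Suppose that for some~$\epsilon$ there are counterexamples~$V$ in
infinitely many dimensions.

\medskip\noindent\textit{Step 1: a measure concentrated near~$V$.}
The function $\psi(s) = \log\sin\min\{a + \eta + s, \pi/2\}$ is concave,
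nondecreasing, and continuously differentiable on~$[0,\infty)$.
Let~$\theta_n$ maximize $n^{-1}\log\omega(V_s) - \psi(s)$
over~$s \geq \eta$; we may take~$\theta_n \leq \pi$.  Comparison
with~$s = \eta$ gives
$\psi(\theta_n) \leq \psi(\eta) - \log\gamma < \log\sin\beta_0$.
Hence~$\theta = \lim_n \theta_n$ satisfies~$a + \eta + \theta \leq \beta_0$,
and in particular~$\theta < \phi$.  Put
\[
  \beta = a + \theta + \eta/2 < \pi/2,\qquad \kappa = \cot\beta,\qquad
  \sigma = 1/\sin\beta = \sqrt{1+\kappa^2}.
\]
Then~$\lim_n \psi'(\theta_n) < \kappa$, and by maximality and concavity
\begin{equation}
  \label{eq:growth}
  \omega(V_s) \leq \omega(V_{\theta_n}) e^{n\psi'(\theta_n)(s-\theta_n)}
  \qquad\text{for~$s \geq \theta_n$.}
\end{equation}

Average~$\kappa\dist(\cdot, V)$ over rotations close to the identity, with
a smooth weight, to get a smooth function~$U$ on the sphere with
$\|\nabla U\| \leq \kappa$ and~$|U - \kappa\dist(\cdot,V)| \leq 1/n$.
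Let~$\nu$ be the probability measure proportional to~$e^{-nU}\omega$.  For
fixed~$\delta > 0$, inequality~\eqref{eq:growth} yields
\begin{equation}
  \label{eq:near}
  \nu(S^{n-1} \setminus V_{\theta_n+\delta})
  \leq \frac{e^2 \int_{\theta_n+\delta}^\infty n\kappa e^{-n\kappa s}
    \omega(V_s)\, ds}{e^{-n\kappa\theta_n}\omega(V_{\theta_n})}
  \longrightarrow 0.
\end{equation}

\medskip\noindent\textit{Step 2: the diffusion.}
Let~$Y_\tau$ be the diffusion on the sphere with
generator~$n^{-1}\Delta - \nabla U\cdot\nabla$, started from~$Y_0 \sim \nu$.
It is stationary, and its semigroup~$P_\tau$ consists of self-adjoint
contractions of~$L^2(\nu)$; see~\cite[Chapter~1]{BGL}.  In terms of a
standard Brownian motion~$B$ in~$\R^n$ independent of~$Y_0$,
\begin{equation}
  \label{eq:sde}
  dY = \sqrt{2/n}\, \Pi_Y\, dB + b(Y)\, d\tau,\qquad
  b(y) = -\frac{n-1}{n} y - \nabla U(y),
\end{equation}
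where~$\Pi_y$ is the orthogonal projection onto~$y^\perp$.  Since
$\nabla U(y) \perp y$, we have~$\|b(y)\| \leq \sigma$.

Let~$T(y)$ be a point of~$V$ closest to~$y$, ties being broken by a fixed
ordering, and put~$X_\tau = T(Y_\tau)$.  For each fixed~$\tau$,
stationarity and~\eqref{eq:near} give
\begin{equation}
  \label{eq:xy}
  \dist(X_\tau, Y_\tau) \leq \theta + \op.
\end{equation}

We now compare~$Y$ with the Ornstein-Uhlenbeck process
\[
  d\xi = \sigma\sqrt{2/n}\, dB - \sigma^2 \xi\, d\tau,
\]
driven by the same~$B$ and started from a Gaussian vector~$\xi_0$
independent of~$(Y_0,B)$.  Each~$\xi_\tau$ is a Gaussian vector independent
of~$Y_0$.  By Itô's formula,~$Z = Y\cdot\xi$ satisfies
\[
  dZ = \Bigl(b(Y)\cdot\xi - \sigma^2 Z + 2\sigma\frac{n-1}{n}\Bigr) d\tau
  + \sqrt{2/n}\, (\Pi_Y \xi + \sigma Y)\cdot dB.
\]
Solve this linear equation up to a fixed time~$\tau$.  The stochastic
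integral has variance~$O(1/n)$, and~$Z_0 = \op$.  Moreover
$b(Y_s)\cdot\xi_s \geq -\sigma\|\xi_s\|$, and~$\|\xi_s\| \to 1$ in~$L^1$
uniformly in~$s$.  Therefore
\[
  Y_\tau\cdot\xi_\tau \geq \int_0^\tau \sigma e^{-\sigma^2(\tau-s)}\, ds
  - \op = (1 - e^{-\sigma^2\tau})\sin\beta - \op.
\]
So for every large fixed~$\tau$ the angle between~$Y_\tau$ and~$\xi_\tau$
is at most $\pi/2 - \beta + \eta/4 + \op$.  Together with~\eqref{eq:xy}
this shows that, for such~$\tau$,
\begin{equation}
  \label{eq:wide}
  X_\tau\cdot\xi_\tau \geq \sin(a + \eta/4) - \op.
\end{equation}

If~$t \leq 0$, we are done.  Indeed,~$V$ then lies in a ball of
radius~$1 \leq d/\sqrt{2}$, and~\eqref{eq:wide}
and~\eqref{eq:chebyshev} give~$\lim_n w(V) > \sin a = d r_k$.  So
Theorem~\ref{thm:ball} applies to~$d^{-1}V$, with~$\epsilon/d^2$ in place
of~$\epsilon$.  From now on let~$t > 0$.

\medskip\noindent\textit{Step 3: independent copies stay close.}
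Let~$(Y^i, X^i, \xi^i)$, for~$i \geq 1$, be copies of these processes with
the same starting point~$Y_0$ but with independent~$B^i$ and~$\xi^i_0$.
For~$\tau > 0$, put
\[
  m(\tau) = \low(\|X^1_\tau - X^2_\tau\|^2).
\]
We show that~$m(\tau) < d^2$ for all~$\tau > 0$.

First,~\eqref{eq:sde} gives~$Y_\tau\cdot Y_0 \geq 1 - \sigma\tau - \op$.
As~$\theta < \phi$, it follows from~\eqref{eq:xy} that
$\lim_n \E\, X_\tau\cdot Y_0 > \cos\phi = \sqrt{t}$ for small~$\tau$.  Since
\[
  \E\, X^1_\tau\cdot X^2_\tau = \E\,\|\E(X_\tau \mid Y_0)\|^2
  \geq (\E\, X_\tau\cdot Y_0)^2,
\]
we get~$m(\tau) < 2(1-t) = d^2$ for small~$\tau$.

Next, by~\eqref{eq:feature},
\[
  \E\, e^{-\lambda\|X^1_\tau - X^2_\tau\|^2}
  = \|P_\tau(\Phi_\lambda \circ T)\|_{L^2(\nu)}^2.
\]
By the spectral theorem the right-hand side is the Laplace transform of a
positive measure, so it is log-convex in~$\tau$.  Passing to the limit
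in~\eqref{eq:laplace}, we find that~$m$ is concave on~$(0,\infty)$, and
hence continuous there.

Finally,~$m(\tau) = d^2$ is impossible, since Lemma~\ref{lem:cluster}
with~$L = k$ would then produce an $\epsilon$-simplex of edge~$d$ in~$V$.
The assertion follows from the intermediate value theorem.

\medskip\noindent\textit{Step 4: a small ball of large width.}
Fix~$\tau$ for which~\eqref{eq:wide} holds and write $m = m(\tau) < d^2$.
Choose~$L \geq 2$ and~$\delta > 0$ with~$m/2 + m/(2L) + 2\delta \leq d^2/2$,
and let $z = L^{-1}\sum_{i \leq L} X^i_\tau$.  By Lemma~\ref{lem:cluster},
with probability bounded away from~$0$ all squared distances~$D_{ij}$
between~$X^1_\tau$, \dots,~$X^{L+1}_\tau$ are within~$\delta$ of~$m$.  In
that case
\[
  \|X^{L+1}_\tau - z\|^2
  = \frac{1}{L}\sum_{i \leq L} D_{i,L+1}
  - \frac{1}{L^2}\sum_{i < j \leq L} D_{ij}
  \leq m + \delta - \frac{L-1}{2L}(m-\delta) \leq \frac{d^2}{2}.
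\]

Let~$V(z)$ be the set of points of~$V$ within distance~$d/\sqrt{2}$ of~$z$,
and take~$w'$ with~$\sin a < w' < \sin(a+\eta/4)$.  By~\eqref{eq:wide}, the
event~$h_{V(z)}(\xi^{L+1}_\tau) \geq w'$ has probability bounded away
from~$0$.  The Gaussian vector~$\xi^{L+1}_\tau$ is independent of~$z$, so
the same is true for some fixed value of~$z$.  For this value,
\eqref{eq:chebyshev} gives~$\lim_n w(V(z)) \geq w' > d r_k$.
Theorem~\ref{thm:ball}, applied to~$d^{-1}V(z)$, now yields an
$\epsilon$-simplex of edge~$d$ in~$V$, a contradiction.
\end{proof}

\section{Simplex-avoiding sets in Euclidean space}
\label{sec:euclid}

The density bound follows by averaging over large spheres.

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Let~$I \subseteq \R^n$ contain no unit $k$-simplex; after removing a null
set we may assume that it is Borel.  Fix~$t \in (0,1)$.  For every~$x$, the
set $\{\, y \in S^{n-1} : x + y/d \in I\,\}$ contains no $(k,t)$-simplex.
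Integration over~$x$ in the cube~$[-T-1/d, T+1/d]^n$ gives
\[
  \vol(I \cap [-T,T]^n) \leq (2T + 2/d)^n \alpha(S^{n-1},k,t).
\]
Hence~$\limsup_n \alpha(\R^n,k)^{1/n} \leq c(k,t)$.  Now let~$t \to 1$.
\end{proof}

\subsection{Arbitrary colorings}

Theorem~\ref{thm:ramsey}(i) is a consequence of Theorem~\ref{thm:euclid}
and the next result.

\begin{theorem}
  \label{thm:transfer}
  If~$n \geq 6k(k-1)$, then~$\chi(\R^n,k) \geq 1/\alpha(\R^n,k)$.
\end{theorem}

For~$k = 2$ this is due to Davies~\cite{Davies}, who needs
only~$n \geq 4$.  We use the circle method, as Magyar~\cite{Magyar} did to
find simplices in dense subsets of~$\Z^n$.  Write
$e(x) = e^{2\pi\mathrm{i}x}$, and let~$\langle x\rangle$ be the distance
from~$x$ to the nearest integer.  The following estimate is of a standard
type.

\begin{lemma}
  \label{lem:bilinear}
  Let~$\theta = p/q + \beta$, with~$p/q$ in lowest terms,
  $1 \leq q \leq 4L$, and~$|\beta| \leq 1/(4qL)$.  Then the operator norm
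  of~$K = (e(2\theta xy))_{0 \leq x,y < L}$ satisfies
  \[
    (\|K\|/L)^4 = O\bigl(q^{-1}(1 + L^2|\beta|)^{-1}\bigr).
  \]
\end{lemma}

\begin{proof}
Summing geometric series, we get
\[
  \|K\|^4 \leq \operatorname{tr}\bigl((K^*K)^2\bigr)
  \leq L \sum_{|h| < L} \min\{L, \langle 2\theta h\rangle^{-1}\}^2.
\]
If~$q \nmid 2h$, then
$\langle 2\theta h\rangle \geq \langle 2hp/q\rangle/2$.  These~$h$
contribute~$O(q^2)$ to the sum in every block of~$q$ consecutive integers,
hence~$O(L^2)$ in total.  If~$2h = qj$,
then~$\langle 2\theta h\rangle = |qj\beta|$ and~$|j| < 2L/q$, so these~$h$
contribute $O(L^2 + \min\{L^3/q, L/(q|\beta|)\})$.  The lemma follows
because~$q(1 + L^2|\beta|) \leq 5L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Fix~$n \geq 12\ell$, an $r$-coloring of~$\R^n$ with no monochromatic unit
$k$-simplex, and an integer~$R \geq 1$.

\medskip\noindent\textit{Step 1: an equidistributed limit.}
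Consider sequences of pairs~$(M,S)$ in which every positive integer divides
all but finitely many of the positive integers~$M$, and in which
$S \subseteq \{0, \ldots, RM-1\}^n$ contains no~$k$ points at mutual
distance~$M$.  Let~$\mathcal{K}$ be the set of all weak limits of the
measures~$M^{-n}\sum_{x \in S} \delta_{x/M}$ along such sequences.  Each
limit has a density~$f\colon [0,R]^n \to [0,1]$, with which we identify it.
By a diagonal argument~$\mathcal{K}$ is weakly compact.  Taking the largest
color class in each grid shows that some~$f \in \mathcal{K}$
has~$\int f \geq R^n/r$.

Let~$\varphi_1 = 1$, $\varphi_2$, \dots\ be dense in~$C([0,R]^n)$.
Maximize~$\int f\varphi_1$ over~$\mathcal{K}$, then~$\int f\varphi_2$ over
the set of maximizers, and so on.  By compactness some~$f$ survives all
stages.  It satisfies~$\int f \geq R^n/r$, and it is not an average of
finitely many elements of~$\mathcal{K}$ unless they all equal~$f$.  Fix a
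sequence~$(M,S)$ with limit~$f$.

For~$q \geq 1$ and~$v \in \{0,\ldots,q-1\}^n$, the pairs
$(M/q, \{\, y \in \Z^n : qy + v \in S\,\})$ eventually form a sequence of
the same kind.  Along any subsequence on which all~$q^n$ of these converge,
the limits belong to~$\mathcal{K}$ and have average~$f$, so they all
equal~$f$.  Thus, for all~$q$ and~$v$,
\begin{equation}
  \label{eq:equidistribution}
  M^{-n} \sum_{x \in S,\ x \equiv v \bmod q} \delta_{x/M}
  \longrightarrow q^{-n} f \qquad\text{weakly.}
\end{equation}

\medskip\noindent\textit{Step 2: the circle method.}
Let~$Q(\bx) = (\|x_i-x_j\|^2)_{i<j}$, let~$\one \in \R^\ell$ be the
all-ones vector, and put
\[
  G_M(\theta) = M^{-nk} \sum_{\bx \in S^k}
  e\bigl(\theta\cdot(Q(\bx) - M^2\one)\bigr).
\]
The integral of~$G_M$ over~$(\R/\Z)^\ell$ is~$0$, since~$S$ contains no
simplex of edge~$M$.  For fixed~$\zeta \in (\Q/\Z)^\ell$
and~$\beta \in \R^\ell$, it follows from~\eqref{eq:equidistribution} and
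the divisibility of~$M$ that
$G_M(\zeta + \beta/M^2) \to s(\zeta) F(\beta)$.  Here~$s(\zeta)$ is the
mean of the periodic function~$e(\zeta\cdot Q(\bx))$ on~$(\Z^n)^k$, and
\[
  F(\beta) = \int f(x_1)\cdots f(x_k)\,
  e\bigl(\beta\cdot(Q(\bx) - \one)\bigr)\, d\bx.
\]

Let~$L = RM$.  By Dirichlet's theorem each coordinate of~$\theta$ can be
written as $\theta_{ij} = \zeta_{ij} + \beta_{ij}/M^2$, where~$\zeta_{ij}$
has denominator~$q_{ij} \leq 4L$
and~$|\beta_{ij}|/M^2 \leq 1/(4q_{ij}L)$.  Choose~$q_{ij}$ minimal.  Any
fixed pair~$(\zeta,\beta)$ occurs in this representation once~$M$ is large.

With all points but~$x_i$ and~$x_j$ fixed, the summand of~$G_M$
is~$e(-2\theta_{ij} x_i\cdot x_j)$ times a function of~$x_i$ and a function
of~$x_j$, both bounded by~$1$.  The matrix of this kernel is an $n$-fold
tensor power, so $|G_M(\theta)| \leq R^{nk}(\|K_{ij}\|/L)^n$,
where~$K_{ij}$ is the matrix of Lemma~\ref{lem:bilinear} for~$\theta_{ij}$.
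Taking the geometric mean over all pairs and using~$n \geq 12\ell$, we get
\[
  |G_M(\theta)| \leq C \prod_{i<j} q_{ij}^{-3} (1 + |\beta_{ij}|)^{-3},
\]
with~$C$ independent of~$M$.  This bound is summable over~$\zeta$ and
integrable over~$\beta$.  In particular~$F$ is integrable, and dominated
convergence gives
\begin{equation}
  \label{eq:circle}
  0 = \lim M^{2\ell} \int G_M(\theta)\, d\theta
  = \Bigl(\sum_\zeta s(\zeta)\Bigr) \int F(\beta)\, d\beta.
\end{equation}

The first factor is not zero.  If~$2\zeta = 0$, then~$e(\zeta\cdot Q(\bx))$
is a character of~$(\Z^n)^k$, so~$s(\zeta) \in \{0,1\}$; also~$s(0) = 1$.
Otherwise, let~$q \geq 2$ be the largest denominator of the
numbers~$2\zeta_{ij}$.  For a given~$q$ there are at
most~$(2q^2)^\ell \leq q^{3\ell}$ such~$\zeta$.  Each
has~$|s(\zeta)| \leq q^{-n/2}$ by the bilinear argument above, because
for~$p/q$ in lowest terms and~$q \mid N$ the matrix
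$(e(pxy/q))_{0 \leq x,y < N}$ has norm~$N/\sqrt{q}$.  These terms
contribute at most~$\sum_{q \geq 2} q^{-3} < 1$ in absolute value.

So~$\int F = 0$ by~\eqref{eq:circle}.  By Fourier inversion, the image of
the measure $f(x_1)\cdots f(x_k)\, d\bx$ under~$Q$ has a continuous density
that vanishes at~$\one$.  Hence
\begin{equation}
  \label{eq:little-o}
  \int_{\|Q(\bx) - \one\|_\infty \leq \epsilon} f(x_1)\cdots f(x_k)\, d\bx
  = o(\epsilon^\ell) \qquad\text{as~$\epsilon \to 0$.}
\end{equation}

\medskip\noindent\textit{Step 3: a measurable set.}
Let~$\delta > 0$, let~$W = \{\, x : f(x) > \delta\,\}$, and let~$I$ be the
set of Lebesgue density points of~$W$.  Suppose that~$p_1$,
\dots,~$p_k \in I$ form a unit $k$-simplex.  Choose~$\rho > 0$ such that,
for each~$i$, the part of the ball~$B(p_i,2\rho)$ outside~$W$ has volume at
most~$\vol B(0,\rho)/(2k)$.  If~$y_1 = 0$
and~$\|y_i - (p_i-p_1)\| \leq \rho$ for~$i \geq 2$, then at least half of
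the points~$x \in B(p_1,\rho)$ satisfy~$x + y_i \in W$ for all~$i$.

The vectors~$p_i - p_1$, for~$i \geq 2$, are linearly independent, so
$(y_2,\ldots,y_k) \mapsto Q(0,y_2,\ldots,y_k)$ is a submersion at the point
they define.  The tuples~$(y_2,\ldots,y_k)$ as above with
$\|Q - \one\|_\infty \leq \epsilon$ therefore have measure at least a
positive constant times~$\epsilon^\ell$ for small~$\epsilon$.  This
contradicts~\eqref{eq:little-o}.

Thus~$I \subseteq [0,R]^n$ contains no unit $k$-simplex,
and~$\vol I \geq (1/r - \delta)R^n$.  Repeating~$I$ with period~$R+2$ gives
$\alpha(\R^n,k) \geq (1/r - \delta)(R/(R+2))^n$.  Let~$\delta \to 0$
and~$R \to \infty$.
\end{proof}

\section{Constructions}
\label{sec:constructions}

It remains to prove parts~(i)--(iii) of Theorem~\ref{thm:sphere} and
part~(ii) of Theorem~\ref{thm:ramsey}.

\subsection{One cap and many caps}

The vertices of a $(k,t)$-simplex sum to a vector of norm~$k\cos a$.  So an
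open cap of radius~$a$ contains no such simplex.  Its measure
is~$(\sin a + o(1))^n$, which together with~\eqref{eq:main} proves
Theorem~\ref{thm:sphere}(i), and also~(iii) for~$t \leq 1/2$.

For~(ii) we trim many caps until they are far apart.  This is the idea
behind the base~$3\sqrt{3}/2$ in~\cite{Davies, Davies2}; for~$k=2$ on the
sphere see also Bikeev, Voronov, and Raigorodskii~\cite{BVR}.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}(ii)]
The condition~$t > t_k$ says that~$\cos^2 a > 1-t$.  Choose
$\eta \in (0,\cos a)$ with~$(\cos a - \eta)^2 > (1-t)(1+\eta)$.  Let~$z_1$,
\dots,~$z_N$ be independent uniform points of the sphere,
where~$N = \lfloor e^{\eta^2 n/8}\rfloor$, and consider the disjoint sets
\[
  I_i = \{\, x \in S^{n-1} : \text{$x\cdot z_i > \cos a$
    and~$x\cdot z_j < \eta$ for all~$j \neq i$}\,\}.
\]
Let~$v$ be the measure of a cap of radius~$a$.  The union~$I$ of the~$I_i$
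has measure at most~$Nv$ and expected measure at
least~$(1 - Ne^{-\eta^2 n/2})Nv$.  With probability at
least~$1 - N^2 e^{-\eta^2 n/2}$ we have~$z_i\cdot z_j \geq -\eta$ for
all~$i$, $j$.  For large~$n$ we can thus fix an outcome with this property
and with~$\omega(I) \geq Nv/2$.

If~$x \in I_i$ and~$y \in I_j$ with~$i \neq j$, then
\[
  2(\cos a - \eta) < (x-y)\cdot(z_i - z_j) \leq \|x-y\|\sqrt{2+2\eta},
\]
so~$\|x-y\| > d$.  A $(k,t)$-simplex in~$I$ would therefore lie in a
single~$I_i$, which is impossible.
\end{proof}

\subsection{Large simplices}

For large~$k$ we use multiple packings, obtained by the usual deletion
argument (cf.\ Blinovsky~\cite{Blinovsky}).

\begin{proof}[Proof of Theorem~\ref{thm:sphere}(iii) for~$t > 1/2$ and of
  Theorem~\ref{thm:ramsey}(ii)]
We treat two spaces at once.  One is the sphere with angular distance, for
which we put~$s = \phi < \pi/4$.  The other is the torus~$\R^n/10\Z^n$, for
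which we put~$s = 1/\sqrt{2}$ and identify subsets with periodic subsets
of~$\R^n$.  In both cases the circumradius of the forbidden simplex
increases to~$s$ as~$k \to \infty$.  Let~$v(r)$ be the normalized measure
of a ball of radius~$r$.

Fix a small~$\eta > 0$ and put~$r = s - \eta$.  Choose~$j$ so that no ball
of radius~$r$ contains a forbidden simplex on~$j$ vertices.  Fix a large
integer~$L$ and pick
\[
  N = \bigl\lfloor v(\eta)^{1/L} v(2s+\eta)^{-1-1/L} \bigr\rfloor
\]
independent uniform points; if~$L$ is large enough, then~$N \to \infty$
with~$n$.  If~$L+1$ points lie in a ball of radius~$2s$, then all points
within~$\eta$ of its center are within~$2s+\eta$ of each of them.  For
given~$L+1$ of our points this has probability at
most~$v(2s+\eta)^{L+1}/v(\eta)$, so the expected number of such subsets is
at most~$N/(L+1)! \leq N/2$.  After deleting a point from each, we obtain a
set~$C$ of at least~$N/2$ points with at most~$L$ in any ball of
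radius~$2s$.

Let~$I$ be the union of the balls of radius~$r$ centered in~$C$.  A
forbidden simplex lies in a ball of radius~$s$, so it meets at most~$L$ of
these balls, and each of them contains fewer than~$j$ of its vertices.
So~$I$ is simplex-avoiding for every~$k \geq Lj$.  Its measure is at
least~$Nv(r)/(2L)$, and on the sphere the $n$th root of this number tends
to
\[
  \frac{\sin(s-\eta)}{\sin(2s+\eta)}
  \biggl(\frac{\sin\eta}{\sin(2s+\eta)}\biggr)^{1/L}.
\]
Letting~$L \to \infty$ and then~$\eta \to 0$ gives
$\sin\phi/\sin 2\phi = 1/(2\sqrt{t})$.  Together with~\eqref{eq:main}, this
proves Theorem~\ref{thm:sphere}(iii).

On the torus, let~$I^-$ be the union of the balls of radius~$r - \eta$
centered in~$C$.  Its measure is at least~$\mu = Nv(r-\eta)/(2L)$, and
\[
  \mu^{1/n} \longrightarrow \frac{s-2\eta}{2s+\eta}
  \biggl(\frac{\eta}{2s+\eta}\biggr)^{1/L},
\]
which can be made arbitrarily close to~$1/2$.  Take a grid
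of~$e^{O(n\log n)}$ points that comes within~$\eta$ of every point of the
torus.  A given grid point is missed by~$\lceil n^2/\mu\rceil$ independent
random translates of~$I^-$ with probability at most~$e^{-n^2}$.  So for
large~$n$ some choice of translates covers the grid, and the corresponding
translates of~$I$ cover the torus.  Coloring each point by the first
translate that contains it gives
$\mchi(\R^n,k) \leq \lceil n^2/\mu\rceil$ for all~$k \geq Lj$.
\end{proof}

\end{document}
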